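\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\U}{\mathbf U}
\newcommand{\Ui}{\mathbf U^\imath}
\newcommand{\B}{\mathbf B}
\newcommand{\f}{\mathbf f}
\newcommand{\E}{\mathbf E}
\newcommand{\e}{\mathbf e}
\newcommand{\D}{\mathbf D}
\newcommand{\mH}{\mathcal H}
\newcommand{\mC}{\mathcal C}
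\newcommand{\mN}{\mathcal N}
\newcommand{\mP}{\mathcal P}
\newcommand{\mK}{\mathcal K}
\newcommand{\mF}{\mathcal F}
\newcommand{\cox}{\mathsf c}
\newcommand{\nn}{\mathsf n}
\newcommand{\bnu}{\boldsymbol\nu}
\newcommand{\bmu}{\boldsymbol\mu}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Positivity of $\imath$-canonical bases in symmetric type]{Positivity of $\imath$-canonical bases in symmetric Kac--Moody type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B37}

\begin{document}

\begin{abstract}
For every quasi-split quantum symmetric pair of symmetric Kac--Moody type, with the standard parameters, we prove that the $\imath$-canonical bases of integrable highest weight modules and of their tensor products have positive transition matrices. We also prove that the $\imath$-canonical basis of the modified coideal subalgebra is positive for multiplication, comultiplication and the action on these modules. For a connected Satake diagram with both black and white nodes, positivity of the transition matrices fails for all parameters.
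\end{abstract}

\maketitle

\section*{Introduction}

Let $\U$ be the quantum group over $\Q(v)$ attached to a symmetric Cartan datum $(I,\cdot)$, not necessarily of finite type, and to an $X$-regular and $Y$-regular root datum. Our conventions are those of \cite{Lu94}. We regard $\Z[I]$ as a subgroup of the weight lattice $X$, and write $i\cdot\lambda$ for the value of the $i$th simple coroot on $\lambda\in X$. We put $\N=\{0,1,2,\dots\}$.

Let $\tau$ be an involution of the root datum, possibly trivial. The quasi-split quantum symmetric pair $(\U,\Ui)$ of Letzter and Kolb (see \cite{Ko14}) is given by the subalgebra $\Ui$ generated by the $K_h$ with $\tau h=-h$ and by
\[
B_i=F_i+v^{s_i}E_{\tau i}K_i^{-1}+\kappa_iK_i^{-1},\qquad i\in I .
\]
As in \cite{BW21}, the integers $s_i$ satisfy $s_i+s_{\tau i}=-i\cdot\tau i$, and $\kappa_i=0$ unless $\tau i=i$ and $i\cdot j$ is even for all $j=\tau j$. We call the parameters \emph{standard} if moreover
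\[
s_i\ge0\ \text{ whenever }\tau i\ne i,\qquad\text{and}\qquad \kappa_i\in\{0,1\}\ \text{ for all } i.
\]
Standard parameters exist for every $(I,\tau)$.

For dominant weights $\lambda_1,\dots,\lambda_k$, the product $L(\lambda_1)\otimes\cdots\otimes L(\lambda_k)$ of integrable highest weight modules has a canonical basis $B(\lambda_1,\dots,\lambda_k)$ (\cite{Lu94,BW16}) and an $\imath$-canonical basis $B^\imath(\lambda_1,\dots,\lambda_k)$ (\cite{BW13,BW18,BW21}). Our first result is the following.

\begin{mainthm}\label{thm:A}
Let $(\U,\Ui)$ be quasi-split with standard parameters, and let $0\le l\le k$. Every $b^\imath\in B^\imath(\lambda_1,\dots,\lambda_k)$ satisfies
\[
b^\imath=\sum_{b_1^\imath,\,b_2}t_{b;b_1,b_2}\,b_1^\imath\otimes b_2,\qquad t_{b;b_1,b_2}\in\N[v^{-1}],
\]
where $b_1^\imath$ runs over $B^\imath(\lambda_1,\dots,\lambda_l)$ and $b_2$ over $B(\lambda_{l+1},\dots,\lambda_k)$.
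\end{mainthm}

Bao \cite{Bao18} proved this for the quasi-split pairs of type AIII/AIV, using Schur duality and Kazhdan--Lusztig bases. His conventions become ours under $E_i\leftrightarrow F_i$, $q\mapsto v^{-1}$, and his four families of parameters are the standard ones in that type. Theorem~\ref{thm:A} covers in addition the split pairs of types ADE, the remaining quasi-split pairs of types D and $\mathrm E_6$, and all symmetric affine and indefinite types.

The modified algebras $\dot\U$ and $\dot\U^\imath$ have canonical bases $\dot\B$ and $\dot\B^\imath$ (\cite{Lu94,BW18,BW21}).

\begin{mainthm}[Theorem~\ref{thm:mod}]\label{thm:B}
Let $(\U,\Ui)$ be quasi-split with standard parameters. With respect to the canonical and $\imath$-canonical bases, the following have all their structure constants in $\N[v,v^{-1}]$: the action of $\dot\U^\imath$ on $L(\lambda_1)\otimes\cdots\otimes L(\lambda_k)$, the multiplication of $\dot\U^\imath$, the comultiplication from $\dot\U^\imath$ to $\dot\U^\imath\otimes\dot\U$, and the natural maps from $\dot\U^\imath$ to $\dot\U$.
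\end{mainthm}

For quasi-split type AIII and its affine analogue, positivity of multiplication and comultiplication was obtained from flag varieties in \cite{LW18,FL15,FLLLW}. Explicit transition matrices in rank one are given in \cite{Ch26}. Brundan, Wang and Webster \cite{BrWW25} categorified $\dot\U^\imath$ in quasi-split symmetric type. Their indecomposable objects give a basis with positive structure constants, which to our knowledge has not been identified with $\dot\B^\imath$ in general. For pairs of diagonal type one has $\dot\U^\imath\cong\dot\U$, and positivity of multiplication is then part of a conjecture of Lusztig, recently proved by Fang and He \cite{FH26a,FH26b}.

The restriction to quasi-split pairs is necessary. Negative coefficients had been seen in examples of type AIII with black nodes \cite{SW23}, and we show that they always occur.

\begin{mainthm}\label{thm:C}
Let $(\U,\Ui)$ be a quantum symmetric pair of symmetric type as in \cite{BW21}, with any parameters allowed there. Suppose that some black node of its Satake diagram is adjacent to a white node. For every sufficiently dominant $\lambda$, some element of $B^\imath(\lambda)$ is not an $\N[v^{-1}]$-combination of $B(\lambda)$.
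\end{mainthm}

\begin{maincor}
Consider a connected Satake diagram of symmetric type with at least one white node. The conclusion of Theorem~\ref{thm:A} holds for some choice of parameters if and only if there is no black node.
\end{maincor}

Remark~\ref{rem:par} shows that the conditions on the parameters cannot be dropped either. We do not treat non-symmetric Cartan data.

The proof starts from a formula for the quasi-$K$-matrix $\Upsilon$ in a Hall algebra, as an exponential sum over nondegenerate bilinear forms (Proposition~\ref{prop:Xi}). The exponential takes care of the arrows which $\tau$ does not reverse, and this is what makes the split types accessible. Letting the forms degenerate, we obtain intersection complexes with Artin--Schreier coefficients. Their restrictions to the zero form give the $\imath$-canonical bases. A single hyperbolic restriction then yields both Theorem~\ref{thm:A} and Theorem~\ref{thm:B}.

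Several ingredients are borrowed. The basis of Theorem~\ref{thm:top} is an $\imath$-analogue of Lusztig's canonical topological basis (\cite[Chap.~30]{Lu94}, \cite{Lu26}). Self-dual representations for an involution reversing all arrows appear in \cite{En09,VV11,Yo16}. The use of hyperbolic restriction for hybrid bases comes from \cite{GH}. Enlarging the Cartan datum and exhausting a module by Demazure modules are techniques of \cite{FaL25,FH26a}. The idea of deducing positivity of multiplication from that of comultiplication is due to \cite{FH26b}.

\section{The Hall algebras}\label{sec:Hall}

\subsection{}\label{sub:sheaves}
Fix a finite field $\F$ of odd characteristic containing $\sqrt{-1}$, and an isomorphism $\overline\Q_\ell\cong\C$. Let $\F_n$ be the extension of degree $n$, and put $v_n=-|\F|^{n/2}$. In formulas about functions on $\F_n$-points, $v$ stands for $v_n$, so that $v^2=|\F_n|$. We write $\e$ for a fixed nontrivial additive character of $\F$ composed with the trace. A regular function $Q$ has an Artin--Schreier sheaf $\mathcal L(Q)$, with trace function $\e(Q)$.

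We write $\chi_\mF$ for the trace functions, for all $n$, of a mixed complex $\mF$. The operation $\{1\}=[1](\frac12)$ preserves weights and multiplies $\chi_\mF$ by $v^{-1}$. ``Simple'' means geometrically simple. Besides the theory of weights \cite{BBD}, we use three facts.
\begin{enumerate}
\item[(S1)] The class of $\mF$ in the Grothendieck group is determined by $\chi_\mF$ (\cite[1.1.2]{La87}).
\item[(S2)] The Fourier--Deligne transform on a vector bundle is an equivalence. It is $t$-exact up to shift, commutes with restriction to open subsets of the base, and induces the finite Fourier transform on trace functions (\cite[1.2, 1.3]{La87}).
\item[(S3)] Let $\Gm$ act linearly on $Z=Z^{<0}\oplus Z^0\oplus Z^{>0}$, decomposed by the sign of the weights. Let $\Res$ be $*$-restriction to $Z^{\ge0}$ followed by $!$-pushforward to $Z^0$. On functions, $\Res\varphi(z)=\sum_{z'\in Z^{>0}}\varphi(z+z')$. On $\Gm$-equivariant complexes, $\Res$ preserves purity and weight, and Verdier duality exchanges it with the functor $\Res$ of the inverse action (\cite{Bra03}).
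\end{enumerate}

\begin{lem}\label{lem:pos}
Let $\mF$ be pure of weight $0$, and let $\mP_\alpha$ be pairwise geometrically non-isomorphic simple perverse sheaves of weight $0$. If $\chi_\mF=\sum c_\alpha\chi_{\mP_\alpha}$ with $c_\alpha\in\Z[v,v^{-1}]$, then $c_\alpha\in\N[v,v^{-1}]$.
\end{lem}

\begin{proof}
Apply (S1) and compare the constituents of weight $-k$. The coefficient of $v^{-k}$ in $c_\alpha$ is the multiplicity of $\mP_\alpha(k/2)$ in ${}^pH^{-k}\mF$.
\end{proof}

\subsection{}
Let $(I,\Omega)$ be a quiver without oriented cycles whose Cartan datum is $(I,\cdot)$. An arrow $h$ goes from $h'$ to $h''$. For $I$-graded spaces $K,W$ we put
\[
\Hom_I(W,K)=\bigoplus_{i\in I}\Hom(W_i,K_i),\qquad \Hom_\Omega(W,K)=\bigoplus_{h\in\Omega}\Hom(W_{h'},K_{h''}),
\]
and similarly for subsets of $\Omega$. If the dimension vectors are $|W|=\mu$ and $|K|=\nu$, let
\begin{align*}
m(\mu,\nu)&=\dim\Hom_I(W,K)+\dim\Hom_\Omega(W,K),\\
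\langle\mu,\nu\rangle&=\dim\Hom_I(W,K)-\dim\Hom_\Omega(W,K).
\end{align*}
Thus $\mu\cdot\nu=\langle\mu,\nu\rangle+\langle\nu,\mu\rangle$. The group $G_V=\prod GL(V_i)$ acts on $\E_V=\Hom_\Omega(V,V)$.

The Hall algebra $\mH=\bigoplus_\nu\mH_\nu$ over $\F_n$ consists of the invariant complex functions on the sets $\E_V(\F_n)$. For $f\in\mH_\mu$ and $f'\in\mH_\nu$, the product is
\[
(ff')(x)=v^{-m(\mu,\nu)}\sum_Rf(x_{V/R})f'(x_R),
\]
where $R$ runs over the $x$-stable subspaces of dimension $\nu$. For $V=W\oplus K$, the corresponding component of the coproduct is
\[
r(f)(x_W,x_K)=v^{\langle|W|,|K|\rangle}\sum_{y\in\Hom_\Omega(W,K)}f(x_W+x_K+y).
\]
Let $\theta_i\in\mH_i$ be the function $1$, and let $r_i(f)\otimes\theta_i$ be the component of $r(f)$ in $\mH\otimes\mH_i$.

Let $\f$ be Lusztig's algebra, with canonical basis $\B$ and bar involution $\psi$. Specialization at $v_n$ maps its integral form to the subalgebra $\mC\subset\mH$ generated by the $\theta_i$, compatibly with $r$. In any fixed degree and for large $n$, the image of $\B$ is a basis of $\mC$ (\cite{Gr95}). Any element of $\f$ thus defines a function for large $n$. The function defined by $b\in\B$ is the trace function of a simple equivariant perverse sheaf $\mP_b$ of weight $0$. The $\mP_b$ are the simple constituents of the direct images of constant sheaves from the varieties of stable flags (\cite[Part~II]{Lu94}, \cite{Lu98}; see \cite[Theorems~3.24--3.26]{Sch09}).

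Let $\mN$ be the orthogonal complement of $\mC$ for the usual Hermitian product of functions. Multiplication is adjoint to $r$, up to nonzero scalars depending on the degrees, and $r(\mC)\subset\mC\otimes\mC$. Hence $\mN$ is a two-sided ideal and $\mH=\mC\oplus\mN$. For the same reason,
\begin{equation}\label{eq:N}
f\in\mH_\nu,\quad \nu\neq0,\quad r_i(f)\in\mN\text{ for all }i\quad\Longrightarrow\quad f\in\mN .
\end{equation}

\subsection{}\label{sub:pre}
From now until the end of Section~\ref{sec:forms}, we assume that every connected component of the quiver is of infinite type. We recall some standard facts (\cite[Chap.~VIII]{ARS}).

The preprojective representations are closed under subobjects and extensions. They form an open subset $\E_V^\circ\subset\E_V$, consisting of finitely many orbits with connected stabilizers. The indecomposable ones can be listed as $P_1,P_2,\dots$ so that $\Hom(P_a,P_{a'})=0$ for $a>a'$ and $\Ext^1(P_a,P_{a'})=0$ for $a\le a'$. Their dimension vectors are distinct real roots. If $T$ has no preprojective summand, then $\Hom(T,P_a)=0=\Ext^1(P_a,T)$. Finally, let $\cox$ be the Coxeter element of the Weyl group induced by the Auslander--Reiten translation. Then $\cox^k|T|\in\N[I]$ for all $k\ge0$, whereas each $|P_a|$ is made negative by some positive power of $\cox$.

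Let $\B^\circ$ be the set of $b\in\B$ such that $\mP_b$ is nonzero on the preprojective locus.

\begin{lem}\label{lem:pre}
\begin{enumerate}
\item The $\mP_b$ with $b\in\B^\circ$ are exactly the intersection complexes of the preprojective orbits. If $O_b$ is the orbit of $b$, then $b=v^{-\dim O_b}$ on $O_b$.
\item Every element of $\mN$ vanishes on the preprojective locus.
\item Every $b\in\B\setminus\B^\circ$ lies in $\sum_\nu\f\,\f_\nu$, where $\nu\ne0$ runs over the degrees such that $\cox^k\nu\in\N[I]$ for all $k\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
As there is no oriented cycle, the constant function $v^{-\dim\E_V}$ on $\E_V$ is a product of divided powers of the $\theta_i$.

(1) By equivariance, each $\mP_b$ with $b\in\B^\circ$ is geometrically the intersection complex of an orbit. For the converse we argue as in \cite{Re03}. Given $P=\bigoplus P_a^{n_a}$, multiply the above constant functions of degrees $n_1|P_1|,n_2|P_2|,\dots$ in this order. The variety of stable flags defining the product is smooth and irreducible. At a generic point the subquotients are the $P_a^{n_a}$, so the representation is $P$, and $P$ has only one flag with these subquotients. The variety therefore maps onto the orbit closure of $P$, generically bijectively. So the intersection complex of this orbit occurs exactly once in the direct image, and evaluating the product on the orbit gives the stated value.

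(2) Let $1_\rho'$ be the characteristic function of the representations of dimension $\rho$ without preprojective summand. The constant function of degree $\nu$ is the sum of all products $1_{P_1^{n_1}}\cdots1_{P_t^{n_t}}1'_\rho$ of degree $\nu$, each multiplied by a power of $v$. By the facts on dimension vectors, at most one nonzero term has a single nontrivial factor. Induction on $\nu$ shows that all the factors lie in $\mC$. Hence $1_P\in\mC$ for every preprojective $P$, which proves (2).

(3) The function $b$ is a combination of functions $1_{P\oplus T}$, with $P$ preprojective and $T\ne0$ without preprojective summand. Each of these is proportional to $1_P1_T$. Projecting to $\mC$ along the ideal $\mN$ gives $b\in\sum_\nu\mC\,\mC_\nu$. This holds for infinitely many values of $v$, hence in $\f$.
\end{proof}

Let $\f^\circ$ be the quotient of $\f$ by the span of $\B\setminus\B^\circ$. It has basis $\B^\circ$, and it specializes to the space of invariant functions on the preprojective locus. By the closure properties above, $\f^\circ$ is a left $\f$-module, and $\psi$ and $r$ descend to it. We write $\widehat\f^\circ$ and $\widehat\mH$ for the products of the homogeneous components.

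\section{Bilinear forms and perverse sheaves}\label{sec:forms}

\subsection{}
We shall need involutions which are defined only on a part of the quiver.

\begin{definition}\label{def:datum}
A \emph{duality datum} on $(I,\Omega)$ consists of a subset $J\subset I$ receiving no arrow from $I\setminus J$, a partition $\Omega_1\sqcup\Omega_2$ of the arrows within $J$, involutions $\tau$ of $J$, $\Omega_1$ and $\Omega_2$, and $\tau$-invariant signs $\epsilon_i$ $(i\in J)$ and $\epsilon_h$ $(h\in\Omega_2)$. We require the following.
\begin{enumerate}
\item If $h:i\to j$, then $\tau h:\tau i\to\tau j$ for $h\in\Omega_1$, and $\tau h:\tau j\to\tau i$ for $h\in\Omega_2$.
\item No arrow of $\Omega_2$ has a $\tau$-fixed end. Every arrow joining $i$ and $\tau i$ is a $\tau$-fixed element of $\Omega_2$.
\item We have $\epsilon_i=-1$ at both ends of every $\tau$-fixed arrow of $\Omega_1$.
\end{enumerate}
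Its \emph{parameters} are $s_i=-1$ and $\kappa_i=(1+\epsilon_i)/2$ if $\tau i=i$. If $\tau i\neq i$, they are $\kappa_i=0$ and
\[
s_i=\#\{h:i\to\tau i\mid\epsilon_h=1\}+\#\{h:\tau i\to i\mid\epsilon_h=-1\}.
\]
\end{definition}

These are standard parameters for $(J,\tau)$. Let $\Upsilon=\sum_{\mu\in\N[J]}\Upsilon_\mu$ be the quasi-$K$-matrix (\cite{BW13,BK19,BW21}). It has $\Upsilon_0=1$ and $\Upsilon_\mu\in\U^+_\mu\cong\f_\mu$, and it satisfies $B_i\Upsilon=\Upsilon\psi(B_i)$ for $i\in J$. Write $\Upsilon'=\Upsilon^{-1}$. Comparing the terms in $\U^+K_i$ of $\Upsilon'B_i=\psi(B_i)\Upsilon'$ by means of \cite[3.1.6]{Lu94}, we get
\begin{equation}\label{eq:rec}
r_i(\Upsilon'_\mu)=(v-v^{-1})\big(v^{i\cdot\mu'-s_i}\,\theta_{\tau i}\Upsilon'_{\mu'}+\kappa_i\,v^{i\cdot(\mu-i)}\,\Upsilon'_{\mu-i}\big),\qquad\mu'=\mu-i-\tau i .
\end{equation}
This recursion determines $\Upsilon$, and shows that $\Upsilon_\mu=0$ unless $\tau\mu=\mu$.

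\subsection{}
Let $S_V$ be the space of bilinear forms $\beta$ on $V$ such that $\beta(V_i,V_j)=0$ unless $i\in J$ and $j=\tau i$, and $\beta(u,u')=\epsilon_i\beta(u',u)$ for $u\in V_i$, $u'\in V_{\tau i}$. Let $S_V^\times$ be the open subset of nondegenerate forms, which may be empty.

For $\beta\in S_V^\times$, let $\E_V^\beta\subset\E_V$ be the subspace defined by
\begin{equation}\label{eq:lin}
\beta(x_hu,u')=\epsilon_h\,\beta(x_{\tau h}u',u)\qquad(h\in\Omega_2,\ u\in V_{h'},\ u'\in V_{(\tau h)'}).
\end{equation}
Define adjoints by $\beta(x^*u,u')=\beta(u,xu')$. Choose one arrow $h$ in each $\tau$-orbit of $\Omega_1$, and sum over these arrows to get
\[
Q_\beta(x)=\sum_{h\ne\tau h}\tr(x_{\tau h}^*x_h)+\frac12\sum_{h=\tau h}\tr(x_h^*x_h).
\]
This is a nondegenerate quadratic form on $\Hom_{\Omega_1}(V,V)$, and $Q_{t\beta}=Q_\beta$ for $t\neq0$.

The same formula defines a nondegenerate quadratic form on $\Hom_{\Omega_1}(V,W)$ when $V$ and $W$ both carry nondegenerate forms. This form is split of even dimension. Indeed, a free orbit contributes a perfect pairing between two spaces, and a fixed arrow contributes the tensor product of two symplectic spaces. For such a form $Q$ on a space $A$ we have
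\begin{equation}\label{eq:gauss}
\sum_{a\in A}\e(\pm Q(a))=v^{\dim A}.
\end{equation}

Let $\phi_\beta(x)=\e(Q_\beta(x))$ for $x\in\E_V^\beta$, and $\phi_\beta(x)=0$ otherwise. For $\mu=|V|$ we put $d(\mu)=\dim S_V+\dim\E_V^\beta$ and
\[
\Xi_\mu=v^{-d(\mu)}\sum_{\beta\in S_V^\times}\phi_\beta\in\mH_\mu,\qquad\Xi=\sum_\mu\Xi_\mu\in\widehat\mH .
\]

\begin{prop}\label{prop:Xi}
The functions $\Xi_\mu$ satisfy the recursion \eqref{eq:rec}. Consequently $\Xi_\mu-\Upsilon'_\mu\in\mN$ for large $n$.
\end{prop}

\begin{proof}
The second assertion follows from the first by induction and \eqref{eq:N}. For the first, we may assume that $S_V^\times\ne\emptyset$ and $k=\dim V_i>0$, since otherwise both sides vanish. Fix a line $\ell\subset V_i$ and $y\in\E_{V/\ell}$. Then
\[
r_i(\Xi_\mu)(y)=v^{\langle\mu-i,i\rangle-d(\mu)}\sum_{\beta\in S_V^\times}\sum_x\phi_\beta(x),
\]
where $x$ runs over the lifts of $y$ with $x\ell=0$. Given $\beta$, put $H=\ell^\perp$, so that $|V/H|=\tau i$.

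\emph{The terms with $\ell\subset H$.} Let $\bar\beta$ be the induced form on $H/\ell$. We claim that the sum over $x$ vanishes unless $H/\ell$ is $y$-stable, and is then a fixed power of $v$ times $\phi_{\bar\beta}(y_{H/\ell})$. The sum is a product of one factor for $\Omega_1$ and one for each orbit in $\Omega_2$.

On $\Omega_1$, the lifts form a coset of $\Hom_{\Omega_1}(V,\ell)$. This space is totally isotropic, with orthogonal space $\Hom_{\Omega_1}(V,H)$. So the factor vanishes unless the $x_h$ have image in $H$. In that case $Q_\beta(x)=Q_{\bar\beta}(y_{H/\ell})$ for every lift.

For $h\in\Omega_2$, a solution of \eqref{eq:lin} amounts to a bilinear form on $V_{h'}\times V_{(\tau h)'}$, which is $\epsilon_h$-symmetric if $\tau h=h$. If $h$ starts at $i$, there is no choice in lifting. As $x_h\ell=0$, equation \eqref{eq:lin} then says that $x_{\tau h}$ has image in $H$ and that \eqref{eq:lin} holds on $H/\ell$. If $h$ ends at $i$, a lift satisfying \eqref{eq:lin} exists exactly when \eqref{eq:lin} holds on $H/\ell$. Then $y$ prescribes all entries of the bilinear form, except for one diagonal entry when $\tau h=h$. So there are $v^2$ such lifts if $\tau h=h$ and $\epsilon_h=1$, and one otherwise. This proves the claim.

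The number of $\beta$ with given $(H,\bar\beta)$ is $(v^2-1)v^{2(k-1)}$ if $\tau i\ne i$, and $(v^2-1)v^{2(k-2+\kappa_i)}$ if $\tau i=i$. Write $(v^2-1)v^{c}$ for its product with the power of $v$ in the claim. Summing over $(H,\bar\beta)$ gives $(v-v^{-1})v^a(\theta_{\tau i}\Xi_{\mu'})(y)$, where
\[
a=1+c+\langle\mu-i,i\rangle-\big(d(\mu)-d(\mu')\big)+m(\tau i,\mu').
\]
The table lists the contributions to these terms. In the two middle rows, $p=\sum_{h''=i}\dim V_{h'}$ and $p'=\sum_{h'=i}\dim V_{h''}$, summed over the arrows of the indicated kind. In the last two rows, $\delta=(1+\epsilon_h)/2$.
\[
\begin{array}{l|cccc}
 & c & \langle\mu-i,i\rangle & d(\mu)-d(\mu') & m(\tau i,\mu')\\ \hline
\text{vertices, if }\tau i\ne i & 2(k-1) & k-1 & 2k-1 & k-1\\
\text{vertices, if }\tau i=i & 2(k-2+\kappa_i) & k-1 & 2k-3+2\kappa_i & k-2\\
\text{arrows of }\Omega_1 & 2p & -p & 2(p+p') & p'\\
\text{non-fixed arrows of }\Omega_2 & 0 & -p & p+p' & p\\
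\text{each }h:i\to\tau i & 0 & 0 & k-1+\delta & 0\\
\text{each }h:\tau i\to i & 2\delta & -k & k-1+\delta & k-1
\end{array}
\]
Adding up, we find $a=i\cdot\mu'-s_i$.

\emph{The terms with $\ell\not\subset H$.} These occur only if $\kappa_i=1$. Then $V=\ell\oplus H$, and all arrows at $i$ within $J$ belong to $\Omega_1$. There are $(v^2-1)v^{2(k-1)}$ forms $\beta$ inducing a given nondegenerate form $\bar\beta$ on $H\cong V/\ell$. By \eqref{eq:gauss} for $\Hom_{\Omega_1}(H,\ell)$, the sum over $x$ is $v^p\phi_{\bar\beta}(y)$. We obtain $(v-v^{-1})v^{a'}\Xi_{\mu-i}(y)$, with
\[
a'=1+2(k-1)+p+(k-1-p)-(k+p+p')=i\cdot(\mu-i).\qedhere
\]
\end{proof}

\subsection{}\label{sub:slice}
We now allow degenerate forms. Put $Z_V=S_V\times\E_V$ and $Z_V^\circ=S_V\times\E_V^\circ$. For $\beta\in S_V$, write $R=\rad\beta$, and let $\bar\beta$ be the induced form on $V/R$. For $f\in\widehat\mH$ we define a $G_V$-invariant function on $Z_V$ by
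\[
\Phi_V(f)(\beta,x)=
\begin{cases}
v^{-m(|V/R|,|R|)-d(|V/R|)}\,\phi_{\bar\beta}(x_{V/R})\,f(x_R),&\text{if $R$ is $x$-stable},\\
0,&\text{otherwise}.
\end{cases}
\]
By definition,
\begin{equation}\label{eq:two}
\Phi_V(f)(0,x)=f(x),\qquad\sum_{\beta\in S_V}\Phi_V(f)(\beta,x)=(\Xi f)(x).
\end{equation}
On $Z_V^\circ$, the function $\Phi_V(f)$ depends only on the values of $f$ at preprojective representations.

Suppose that $V=K\oplus W$ with $S_W^\times\neq\emptyset$, and put $\nu=|K|$, $\mu=|W|$. Consider
\[
\Sigma=S_K\times S_W^\times\times\E_V\subset Z_V .
\]
Let $u\in\Hom_I(K,W)$ act as $1+u\in G_V$. This gives an open embedding
\begin{equation}\label{eq:chart}
\Hom_I(K,W)\times\Sigma\longrightarrow Z_V,
\end{equation}
whose image is the locus where $\beta|_W$ is nondegenerate. We write $x=(x_{11},x')$ and $x'=(x_{12},x_{21},x_{22})$, where $x_{11}\in\E_K$, $x_{12}\in\Hom_\Omega(W,K)$, $x_{21}\in\Hom_\Omega(K,W)$ and $x_{22}\in\E_W$. Put $A=\Hom_{\Omega_1}(K,W)$.

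For $(\beta_1,\gamma)\in S_K\times S_W^\times$, let $Y(\beta_1,\gamma)$ be the space of those $x'$ such that $x_{22}\in\E_W^\gamma$ and
\[
\gamma(x_{21,h}u,u')=\epsilon_h\,\beta_1(x_{12,\tau h}u',u)\qquad(h\in\Omega_2,\ u\in K_{h'},\ u'\in W_{(\tau h)'}).
\]
These conditions involve only the arrows of $\Omega_2$. The displayed one determines $x_{21,h}$, so the spaces $Y(\beta_1,\gamma)$ form a vector bundle $Y$.

\begin{lem}\label{lem:slice}
There is a $G_K\times G_W$-invariant regular function $q(\beta_1,\gamma,x_{12},x_{22},\xi)$, where $\xi\in A^*$, involving only the arrows of $\Omega_1$, with the following property. Put
\[
\Gamma(\beta_1,\gamma,x')=v^{-m(\mu,\nu)-d(\mu)-2\dim A}\;1_{Y(\beta_1,\gamma)}(x')\sum_{\xi\in A^*}\e\big(q+\xi(x_{21})\big).
\]
Then $\Phi_V(f)(\beta_1\oplus\gamma,x)=\Phi_K(f)(\beta_1,x_{11})\,\Gamma(\beta_1,\gamma,x')$ for all $f$. Moreover
\begin{equation}\label{eq:G0}
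\Gamma(0,\gamma,x')=v^{-m(\mu,\nu)-d(\mu)}\,\delta_{x_{21},0}\,\phi_\gamma(x_{22}).
\end{equation}
\end{lem}

\begin{proof}
Let $R=\rad\beta_1$ and $\bar A=\Hom_{\Omega_1}(K/R,W)\subset A$. The quadratic form attached to $\bar\beta_1\oplus\gamma$ is the orthogonal sum of $Q_{\bar\beta_1}$, $Q_\gamma$, a form $Q_{12}$ in $x_{12}$, and a form $Q_{21}$ on $\bar A$.

Up to constants depending only on the arrows, $Q_{12}$ is given by the tensor $\gamma^{-1}\otimes\beta_1$, so it is regular in $(\beta_1,\gamma,x_{12})$. The form $Q_{21}$ is given by $\bar\beta_1^{-1}\otimes\gamma$. Transport it to $\bar A^*$ by its polarization, and pull it back to a form $Q_{21}^\vee$ on $A^*$. Then $Q_{21}^\vee$ is given by $\beta_1\otimes\gamma^{-1}$, so it is regular as well. We set
\[
q=Q_\gamma(x_{22})+Q_{12}(x_{12})-Q_{21}^\vee(\xi).
\]
Completing the square and using \eqref{eq:gauss}, we get for $a\in A$
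\[
\sum_{\xi\in A^*}\e\big(\xi(a)-Q_{21}^\vee(\xi)\big)=
\begin{cases}v^{2\dim A-\dim\bar A}\,\e(Q_{21}(a)),&a\in\bar A,\\0,&a\notin\bar A.\end{cases}
\]
This accounts for the arrows of $\Omega_1$. For the arrows of $\Omega_2$, stability of $R$ together with \eqref{eq:lin} on $V/R$ is equivalent to \eqref{eq:lin} for the degenerate form on $V$. The latter splits into \eqref{eq:lin} for $(\beta_1,x_{11})$ and the equations of $Y$. Arrows ending outside $J$ impose no condition. The powers of $v$ agree because, for $\omega=|K/R|$,
\[
d(\omega+\mu)=d(\omega)+d(\mu)+m(\mu,\omega)+\dim\bar A .
\]
Formula \eqref{eq:G0} is the case $\beta_1=0$.
\end{proof}

\subsection{}
For $b\in\B^\circ$, let $Z_{V,b}\subset Z_V$ be the locus where $R=\rad\beta$ is $x$-stable of dimension $|b|$, the restriction $x_R$ belongs to $O_b$, and $x_{V/R}\in\E_{V/R}^{\bar\beta}$. If it is nonempty, it is smooth and irreducible of dimension $m(\mu,|b|)+d(\mu)+\dim O_b$, where $\mu=|V|-|b|$. We define
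\[
\mP_{V,b}=\text{the intermediate extension to $Z_V$ of }\mathcal L\big(Q_{\bar\beta}(x_{V/R})\big)\{\dim Z_{V,b}\},
\]
and $\mP_{V,b}=0$ if the locus is empty. The nonzero $\mP_{V,b}$ are simple of weight $0$, and have distinct supports. They are equivariant for $G_V$ and for the scaling of $\beta$.

Let $\D$ be Verdier duality followed by pullback along $x\mapsto\sqrt{-1}\,x$. Both operations replace $\mathcal L(Q)$ by $\mathcal L(-Q)$, and scaling $x$ preserves each of the finitely many preprojective orbits. Hence $\D$ fixes $\mP_{V,b}$ and $\mP_b$.

Let $i_0:\E_V\to Z_V$ be the zero section. Define $f_b\in\widehat\mH$ by $f_b=\chi_{i_0^*\mP_{V,b}}$ on each $\E_V$.

\begin{lem}\label{lem:trace}
We have $\chi_{\mP_{V,b}}=\Phi_V(f_b)$.
\end{lem}

\begin{proof}
Let $\mathcal O$ denote the open locus where $\rad\beta$ has total dimension at most that of $|b|$. Within $\mathcal O$, the conditions defining $Z_{V,b}$, except for $x_R\in O_b$, define a closed subvariety. It is smooth over the stack of representations of dimension $|b|$. Therefore $\chi_{\mP_{V,b}}=\Phi_V(b)$ on $\mathcal O$.

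Take $V=K\oplus W$ as in \S\ref{sub:slice}, and write $Y=Y'\times A$. Pull $\mP_{K,b}$ back to $\E_K\times Y'\times A^*$, which is smooth over $Z_K$ with geometrically connected fibres. Tensor with $\mathcal L(q)$, take the Fourier transform along $A^*$, and push forward along the closed embedding $\E_K\times Y\to\Sigma$. By (S2), and after a suitable shift and twist, we get a complex $\mF$ with $\chi_\mF=\chi_{\mP_{K,b}}\Gamma$ which is zero or a shifted simple perverse sheaf. If $\mF\ne0$, it is nonzero on $\mathcal O\cap\Sigma$, because the construction is local over $S_K$.

By \eqref{eq:chart} and equivariance, $\mP_{V,b}|_\Sigma$ is also zero or a shifted simple perverse sheaf which is nonzero on $\mathcal O\cap\Sigma$. By Lemma~\ref{lem:slice}, the two complexes have the same trace functions on $\mathcal O\cap\Sigma$. By (S1) and the uniqueness of intermediate extensions, they have the same trace functions on $\Sigma$. At $\beta_1=0$ this gives
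\[
\chi_{\mP_{V,b}}(0\oplus\gamma,x)=f_b(x_{11})\,\Gamma(0,\gamma,x')=\Phi_V(f_b)(0\oplus\gamma,x).
\]
Every $\F_n$-point of $Z_V$ is $G_V(\F_n)$-conjugate to such a point, for some $K$ and $W$.
\end{proof}

\begin{thm}\label{thm:top}
For each $b\in\B^\circ$ there is an element of $\widehat\f^\circ$ of the form
\[
\hat b=b+\sum_{|b'|>|b|}p_{b',b}\,b',\qquad p_{b',b}\in v^{-1}\N[v^{-1}],
\]
such that $\Upsilon\psi(\hat b)=\hat b$, and such that $\chi_{\mP_{V,b}}=\Phi_V(\hat b)$ on $Z_V^\circ$ for all $V$.
\end{thm}

\begin{proof}
Let $\pi:Z_V\to\E_V$ be the projection. Apply (S3) to the scaling of $\beta$. It shows that $\mF=i_0^*\mP_{V,b}$ is pure of weight $0$ and that $\D\mF\cong\pi_!\mP_{V,b}$. By Lemma~\ref{lem:trace} and \eqref{eq:two}, we have $\chi_{\D\mF}=\Xi f_b$. Proposition~\ref{prop:Xi} and Lemma~\ref{lem:pre}(2) then give, for large $n$,
\begin{equation}\label{eq:dual}
\chi_{\D\mF}=\Upsilon'f_b\qquad\text{on }\E_V^\circ .
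\end{equation}

We have $\mF=0$ unless $|V|\ge|b|$, and $\mF=\mP_b$ if $|V|=|b|$. If $|V|>|b|$, then $\mF$ lies in negative perverse degrees, as $Z_{V,b}$ does not meet the zero section. By purity and equivariance, its class on $\E_V^\circ$ is that of
\[
\bigoplus_{b'\in\B^\circ,\ k\ge1}\mP_{b'}\otimes A_{b',k}\{k\},
\]
where the $A_{b',k}$ are Frobenius modules whose eigenvalues have absolute value $1$. Let $a_{b',k}(z)$ be the multiplicity of the eigenvalue $z$.

We show by induction on $|V|$ that all eigenvalues equal $1$. By induction, the components of $f_b$ of degree smaller than $|V|$ are specializations of fixed elements of $\f^\circ$ on the preprojective locus. The coefficient of $b'$ in \eqref{eq:dual} therefore reads
\[
\sum_zz^n\sum_{k\ge1}\big(a_{b',k}(z^{-1})\,v_n^k-a_{b',k}(z)\,v_n^{-k}\big)=\varrho(v_n)\qquad(n\gg0)
\]
for some $\varrho\in\Q(v)$. The numbers $z|\F|^{k/2}$, for $|z|=1$ and $k\in\Z$, are pairwise distinct, so their sequences of powers are linearly independent. After clearing the denominator of $\varrho$, we see that for $z\ne1$ the inner sum vanishes as a Laurent polynomial. Hence $a_{b',k}(z)=0$ for $z\neq1$.

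Put $p_{b',b}=\sum_k\dim A_{b',k}\,v^{-k}$. Then $f_b=\hat b$ on the preprojective locus, and \eqref{eq:dual} says that $\psi(\hat b)=\Upsilon'\hat b$.
\end{proof}

\subsection{}\label{sub:sharp}
Let $V=V^0\oplus V^-\oplus V^+$, and let $\Gm$ act on the summands with weights $0,-1,1$. Take three disjoint copies of the quiver, with vertex set $I^\sharp=I\times\{0,-,+\}$. Give it the duality datum with $\tau(i,\varepsilon)=(\tau i,-\varepsilon)$ and $\tau(h,\varepsilon)=(\tau h,-\varepsilon)$, and with the inherited partition and signs. Its parameters are the old ones on $J\times\{0\}$ and zero on $J\times\{\pm\}$. We mark the objects attached to it by $\sharp$. Its degrees are triples $\bnu=(\nu^0,\nu^-,\nu^+)$.

The fixed space $Z_V^0$ is exactly $Z_V^\sharp$. The function $\phi_\beta$ of a fixed form $\beta$ restricts to $\phi_\beta^\sharp$, for the evident choice of orbit representatives.

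For a $\Gm$-module $N$ put $\sgn N=\dim N^{>0}-\dim N^{<0}$. Let $K$ and $W$ be $I^\sharp$-graded of dimensions $\bnu$ and $\bmu$, and let $\gamma\in S_W^\times$ be $\Gm$-fixed. Define
\[
N_{K,W}=\Hom_I(K,W)\oplus\Hom_\Omega(W,K)\oplus S_W\oplus\E_W^\gamma,\qquad\sigma(\bnu,\bmu)=\sgn N_{K,W}.
\]
The integer $\sigma(\bnu,\bmu)$ does not depend on $\gamma$.

\begin{lem}\label{lem:res}
For $f\in\widehat\mH$, define $f^\sharp\in\widehat\mH^\sharp$ by $f^\sharp(x)=\Res\Phi_V(f)(0,x)$ for every $I^\sharp$-graded $V$. Let $(\beta,x)\in Z_V^\sharp$, and let $\bnu$ and $\bmu$ be the dimensions of $\rad\beta$ and $V/\rad\beta$. Then
\[
\Res\Phi_V(f)(\beta,x)=v^{\sigma(\bnu,\bmu)}\,\Phi_V^\sharp(f^\sharp)(\beta,x).
\]
\end{lem}

\begin{proof}
Let $K=\rad\beta$, choose a graded complement $W$, and put $\gamma=\beta|_W$. The chart \eqref{eq:chart} is $\Gm$-equivariant and contains $(\beta,x)$. So it contains all points attracted to $(\beta,x)$, and it identifies their set with
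\[
\Hom_I(K,W)^{>0}\times S_K^{>0}\times(\gamma+S_W^{>0})\times(x+\E_V^{>0}).
\]
We claim that the sum of $\Gamma(\beta_1,\gamma_1,y')$ over all $y'$ attracted to $x'$ does not depend on $(\beta_1,\gamma_1)\in S_K^{>0}\times(\gamma+S_W^{>0})$. The arrows of $\Omega_1$ and of $\Omega_2$ give separate factors, and the other arrows give a constant.

For $\Omega_1$, summation over $y_{21}$ forces $\xi$ to vanish on $A^{>0}$, that is, $\xi\in(A^*)^{\ge0}$. All arguments of $q$ then have limits as $t\to0$. Being invariant and regular, $q$ equals its value at the limit, which does not involve $(\beta_1,\gamma_1)$.

For $\Omega_2$, note that $Y$ is an equivariant subbundle of a trivial bundle. So $Y(0,\gamma)$ is the limit of $t\cdot Y(\beta_1,\gamma_1)$ as $t\to0$. It is thus the associated graded space of $Y(\beta_1,\gamma_1)$ for the descending filtration by weights. Hence the two spaces contain the same number of points attracted to $x'$. This proves the claim.

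We may therefore compute the sum at $(0,\gamma)$, using \eqref{eq:G0} and the invariance of $Q_\gamma$. Put $N=N_{K,W}$. Its dimension is $m(|W|,|K|)+d(|W|)$, so Lemma~\ref{lem:slice} gives
\[
\Res\Phi_V(f)(\beta,x)=v^{2\dim N^{>0}-\dim N}\,\delta_{x_{21},0}\,\phi_\gamma(x_{22})\,f^\sharp(x_{11}).
\]
The value $\Phi_V^\sharp(f^\sharp)(\beta,x)$ is the same expression with exponent $-\dim N^0$.
\end{proof}

We call a function $\nn:\N[I^\sharp]\to\Z$ \emph{admissible} if, for all $\mu=\tau\mu\in\N[J]$ and $i\in J$,
\begin{equation}\label{eq:adm}
\begin{split}
\nn\big(\bnu+(\mu,0,0)\big)&=\nn(\bnu),\\
\nn\big(\bnu+(0,\tau i,i)\big)&=\nn(\bnu)+s_i+(\tau i-i)\cdot\nu^0-i\cdot\nu^- .
\end{split}
\end{equation}

\begin{lem}\label{lem:sigma}
Let $\nn$ be admissible, and put $a(\bnu)=\nn(\bnu)+\langle\nu^0+\nu^-,\nu^+\rangle-\langle\nu^0,\nu^-\rangle$. Then $\sigma(\bnu,\bmu)=a(\bnu)-a(\bnu+\bmu)$.
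\end{lem}

\begin{proof}
Let $W,W'$ carry fixed nondegenerate forms $\gamma,\gamma'$. The $\Gm$-modules $S_W$, $\Hom_I(W,W')$ and $\Hom_{\Omega_1}(W,W')$ are self-dual, so $\sgn$ vanishes on them. Moreover
\[
\E_{W\oplus W'}^{\gamma\oplus\gamma'}\cong\E_W^\gamma\oplus\E_{W'}^{\gamma'}\oplus\Hom_\Omega(W',W)\oplus\Hom_{\Omega_1}(W,W').
\]
It follows that $\sigma(\bnu,\bmu+\bmu')=\sigma(\bnu,\bmu)+\sigma(\bnu+\bmu,\bmu')$. So it suffices to treat $\bmu=(\mu,0,0)$ and $\bmu=(0,\tau i,i)$. The definition gives
\begin{align*}
\sigma\big(\bnu,(\mu,0,0)\big)&=\langle\mu,\nu^--\nu^+\rangle,\\
\sigma\big(\bnu,(0,\tau i,i)\big)&=\langle i,\nu^0+\nu^-\rangle-\langle\tau i,\nu^0+\nu^+\rangle+\sgn\E_W^\gamma .
\end{align*}
In the second case,
\[
\sgn\E_W^\gamma=\#\{h:\tau i\to i\mid\epsilon_h=1\}-\#\{h:i\to\tau i\mid\epsilon_h=1\}=-s_i-\langle\tau i,i\rangle,
\]
also when $\tau i=i$. In both cases the result agrees with \eqref{eq:adm}.
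\end{proof}

\subsection{}
For $b\in\B^\circ$, define $c^b_{b_1,b_2}\in\Z[v,v^{-1}]$ and an element $\rho(b)$ of the completion of $(\f^\circ)^{\otimes3}=\f^{\sharp\circ}$ by
\[
r(\hat b)=\sum_{b_1,b_2}c^b_{b_1,b_2}\,\hat b_1\otimes b_2,\qquad
\rho(b)=\sum_{b',b_0,b_-,b_+}c^b_{b',b_+}\,\overline{c^{b'}_{b_0,b_-}}\;\hat b_0\otimes b_-\otimes b_+ .
\]
Here the bar sends $v$ to $v^{-1}$, and the sums are finite in each degree. Theorem~\ref{thm:top}, applied to $I^\sharp$, provides elements $\hat{\mathbf b}$ for $\mathbf b\in(\B^\circ)^3$.

\begin{thm}\label{thm:res}
Let $\nn$ be admissible and $b\in\B^\circ$. Then
\[
\sum_{\bnu}v^{\nn(\bnu)}\rho(b)_{\bnu}=\sum_{\mathbf b}t_{\mathbf b}\,\hat{\mathbf b},\qquad\text{with }t_{\mathbf b}\in\N[v,v^{-1}].
\]
\end{thm}

\begin{proof}
By unitriangularity there is such an expansion with $t_{\mathbf b}\in\Z[v,v^{-1}]$. We work on the preprojective part of the fixed loci. All points attracted to it lie in $Z_V^\circ$, where $\chi_{\mP_{V,b}}=\Phi_V(\hat b)$.

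Suppose first that $V^-=0$. Then $f^\sharp_{\bnu}=v^{-\langle\nu^0,\nu^+\rangle}r(f)_{\nu^0,\nu^+}$ and $\sigma(\bnu,\bmu)=-\langle\mu^0,\nu^+\rangle$. By Lemma~\ref{lem:res},
\[
\chi_{\Res\mP_{V,b}}=v^{-\langle|V^0|,|V^+|\rangle}\sum_{b_0,\ |b_+|=|V^+|}c^b_{b_0,b_+}\;\chi_{\mP_{V^0,b_0}\boxtimes\mP_{b_+}} .
\]
By (S1) this is an identity in the Grothendieck group. Apply $\D$ and use (S3). We find that if instead $V^+=0$, then
\[
\chi_{\Res\mP_{V,b}}=v^{\langle|V^0|,|V^-|\rangle}\sum_{b_0,\ |b_-|=|V^-|}\overline{c^b_{b_0,b_-}}\;\chi_{\mP_{V^0,b_0}\boxtimes\mP_{b_-}} .
\]

For general $V$, the space $S_V^{>0}$ consists of the forms whose only components pair $V^-$ with $V^-\oplus V^0$. The space $\E_V^{>0}$ consists of the maps $V^0\oplus V^-\to V^+$ and $V^-\to V^0$. So at $\beta=0$ the function $\Res\Phi_V(\hat b)$ may be computed in two steps: first for the decomposition $(V^0\oplus V^-)\oplus V^+$ with weights $0,1$, and then for $V^0\oplus V^-$ with weights $0,-1$. The two formulas above give
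\[
(\hat b)^\sharp_{\bnu}=v^{-\langle\nu^0+\nu^-,\nu^+\rangle+\langle\nu^0,\nu^-\rangle}\rho(b)_{\bnu}.
\]
Thus the left side in the theorem equals $\sum_{\bnu}v^{a(\bnu)}(\hat b)^\sharp_{\bnu}$. Apply $\Phi_V^\sharp$ to both sides. By Lemmas~\ref{lem:res} and~\ref{lem:sigma}, we obtain
\[
v^{a(|V^0|,|V^-|,|V^+|)}\,\chi_{\Res\mP_{V,b}}=\sum_{\mathbf b}t_{\mathbf b}\,\chi_{\mP^\sharp_{V,\mathbf b}}\qquad\text{on }Z_V^{\sharp\circ}.
\]
The complex $\Res\mP_{V,b}$ is pure of weight $0$ by (S3). Given $\mathbf b$, take $V$ of dimension $|\mathbf b|$. Then $\mP^\sharp_{V,\mathbf b}$ is nonzero on $Z_V^{\sharp\circ}$, and Lemma~\ref{lem:pos} shows that $t_{\mathbf b}\in\N[v,v^{-1}]$.
\end{proof}

\section{Based modules and the $K$-matrix}\label{sec:based}

In this section $\tau$ and the parameters are still given on a subset $J\subset I$. Let $\U_J$ be the subalgebra generated by $E_i,F_i,K_i^{\pm1}$ for $i\in J$, and let $\Theta_J$ be its quasi-$R$-matrix. Recall that
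\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad\Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i .
\]
We write $\eta_\lambda$, or simply $\eta$, for the highest weight vector of $L(\lambda)$.

\subsection{}\label{sub:can}
The \emph{standard basis} $\mathsf S$ of $L(\lambda_1)\otimes\cdots\otimes L(\lambda_k)$ consists of the tensor products of canonical basis elements. Write $s<s'$ if, for every $a$, the weight of the last $a$ factors of $s'$ exceeds that of $s$ by an element of $\N[I]$, and not all these elements are zero.

Let $\psi'$ be an anti-linear operator with $\psi'(s)\in s+\sum_{s'>s}\Q(v)s'$ for all $s\in\mathsf S$. We call a vector \emph{$\psi'$-canonical with leading term $s$} if it is fixed by $\psi'$ and lies in $s+v^{-1}\Z[v^{-1}]\mathsf S$.

\begin{lem}\label{lem:uniq}
A $\psi'$-fixed vector in $v^{-1}\Z[v^{-1}]\mathsf S$ is zero. A $\psi'$-canonical vector is determined by its leading term $s$, and it lies in every $\psi'$-stable subspace spanned by a subset of $\mathsf S$ containing $s$.
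\end{lem}

\begin{proof}
In a fixed vector, the coefficient of a minimal element of the support is bar-invariant. This gives the first assertion. The others follow by applying it to a difference and in a quotient.
\end{proof}

The canonical basis consists of the $\psi$-canonical vectors, where $\psi$ is built from the quasi-$R$-matrix of $\U$. The $\imath$-canonical vectors are the $\psi_\imath$-canonical ones, where $\psi_\imath=\Upsilon\circ\psi$. We write $b^\imath$ for the one with the same leading term as $b$. For $J=I$ they exist and form a basis by \cite{BW21}. The operator $\psi_\imath$ commutes with $B_i$ and inverts $K_iK_{\tau i}^{-1}$, for $i\in J$.

The \emph{Cartan embedding} $L(\lambda_1+\dots+\lambda_k)\to L(\lambda_1)\otimes\cdots\otimes L(\lambda_k)$ commutes with $\psi$, and respects the integral forms and the crystal bases. So it maps the canonical basis onto the set of canonical basis elements whose leading terms lie in the connected component of $\eta\otimes\cdots\otimes\eta$ in the crystal. It also preserves $\imath$-canonical vectors.

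\subsection{}
For $w$ in the Weyl group, let $\eta_{w\lambda}\in B(\lambda)$ be the extremal vector of weight $w\lambda$. We have $b^+\eta_{w\lambda}\in B(\lambda)\cup\{0\}$ for all $b\in\B$. The Demazure modules $\U^+\eta_{w\lambda}$ increase with $w$ in the Bruhat order, and their union is $L(\lambda)$. For these facts see \cite[\S3.2]{Ka93} and \cite[\S8.2]{Ka94}.

\begin{prop}\label{prop:dem}
Assume the setting of Section~\ref{sec:forms}. Let $w=\cox^{-t}$ with $t\ge0$, and put $\xi=\eta_{w\lambda}$. The map $x\mapsto x^+\xi$ induces a map $\widehat\f^\circ\to L(\lambda)$, and
\[
\hat b^+\xi=(b^+\xi)^\imath\qquad(b\in\B^\circ),
\]
where $0^\imath=0$. Any given element of $B(\lambda)$ has the form $b^+\xi$ once $t$ is large.
\end{prop}

\begin{proof}
If $\nu\ne0$ and $\cox^t\nu\in\N[I]$, then $w\lambda+\nu=w(\lambda+\cox^t\nu)$ is not a weight of $L(\lambda)$. By Lemma~\ref{lem:pre}(3), the map factors through $\f^\circ$. It vanishes in all but finitely many degrees. The formula now follows from Theorem~\ref{thm:top} and Lemma~\ref{lem:uniq}. Finally, the powers of a reduced word for $\cox^{-1}$ are reduced, since all components are of infinite type (\cite{Sp09}). So any element of the Weyl group is below $\cox^{-t}$ for large $t$.
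\end{proof}

\subsection{}\label{sub:K}
Let $M'$ and $M''$ be tensor products of integrable highest weight modules, possibly empty, and let $L=L(\lambda)$. Let $L^\dagger$ be the $\U_J$-module $L$ on which $E_i,F_i,K_i$ act as $F_{\tau i},E_{\tau i},K_{\tau i}^{-1}$. If $J=I$, it is the lowest weight module ${}^\omega L(\tau\lambda)$, with its canonical basis and with lowest weight vector $\eta_\lambda$.

Choose a function $g:X\times X\to\Z$ such that, for $i\in J$,
\begin{equation}\label{eq:g}
\begin{split}
g(\zeta-i,\zeta')-g(\zeta,\zeta')&=(\tau i-i)\cdot\zeta',\\
g(\zeta,\zeta'-i)-g(\zeta,\zeta')&=s_i+(\tau i-i)\cdot\zeta+\tau i\cdot\zeta' .
\end{split}
\end{equation}
These difference equations are compatible because $\tau i\cdot j=\tau j\cdot i$. Since $s_i+s_{\tau i}=-i\cdot\tau i$, they imply
\begin{equation}\label{eq:g3}
g(\zeta,\zeta'+\tau i)-g(\zeta,\zeta')=s_i+(\tau i-i)\cdot\zeta-i\cdot\zeta' .
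\end{equation}
Let $G$ act on $M'_\zeta\otimes L_{\zeta'}$ by $v^{g(\zeta,\zeta')}$, and define the linear map
\[
\mK=G\circ(\psi_\imath\otimes\psi)\circ\psi_\imath:\ M'\otimes L\longrightarrow M'\otimes L^\dagger .
\]
This is a form of the tensor $K$-matrix of \cite{Ko20}; compare \cite{BWW20}.

\begin{lem}\label{lem:K}
The map $\mK$ commutes with $B_i$ for $i\in J$. If $m\in M'$ is $\imath$-canonical, then $m\otimes\eta$ is fixed by $\psi_\imath$, and $\mK$ multiplies it by a power of $v$.
\end{lem}

\begin{proof}
Put $k_i=K_iK_{\tau i}^{-1}$. We have
\[
\Delta(B_i)=B_i\otimes K_i^{-1}+1\otimes F_i+v^{s_i}k_i^{-1}\otimes E_{\tau i}K_i^{-1}.
\]
The map $(\psi_\imath\otimes\psi)\psi_\imath$ intertwines this operator with
\[
B_i\otimes K_i+1\otimes F_i+v^{-s_i}k_i\otimes E_{\tau i}K_i .
\]
By \eqref{eq:g} and \eqref{eq:g3}, conjugation by $G$ turns the latter, term by term, into
\[
B_i\otimes K_{\tau i}+v^{s_i}k_i^{-1}\otimes F_iK_{\tau i}+1\otimes E_{\tau i},
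\]
which is the action of $B_i$ on $M'\otimes L^\dagger$. Since all $E_j$ kill $\eta$, we have $\psi_\imath(m\otimes\eta)=\psi_\imath(m)\otimes\eta$. By Lemma~\ref{lem:uniq}, the weights occurring in $m$ differ by $\tau$-invariant elements of $\Z[J]$. So $G$ acts on $m\otimes\eta$ by a single power of $v$.
\end{proof}

On $L^\dagger\otimes M''$ we put $\psi^\dagger=\Theta_J\circ(\psi\otimes\psi)$. We call the $(\psi_\imath\otimes\psi^\dagger)$-canonical vectors of $M'\otimes L^\dagger\otimes M''$ \emph{hybrid vectors}. If $J=I$, they are the $b_1^\imath\otimes b_2$ with $b_1^\imath$ in the $\imath$-canonical basis of $M'$ and $b_2$ in the canonical basis of ${}^\omega L(\tau\lambda)\otimes M''$ (\cite[24.3]{Lu94}, \cite{BW16}).

\begin{prop}\label{prop:cartan}
Assume the setting of Section~\ref{sec:forms}. Let $y$ be a canonical basis element of $M'\otimes L\otimes M''$ in the image of the Cartan embedding. Then $y^\imath$ exists, and $(\mK\otimes1)(y^\imath)$ is an $\N[v,v^{-1}]$-combination of hybrid vectors.
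\end{prop}

\begin{proof}
The Cartan embeddings into $M'$ and $M''$ are compatible with $\mK$, and preserve canonical, $\imath$-canonical and hybrid vectors. So we may assume that $M'$ and $M''$ are simple. Let $w=\cox^{-t}$ with $t$ large. Let $\xi^0,\xi^-,\xi^+$ be the corresponding extremal vectors of $M',L,M''$, of weights $\zeta^0,\zeta^-,\zeta^+$. To lighten the notation, we let $x\in\f$ act as $x^+$. By Proposition~\ref{prop:dem},
\[
y^\imath=\hat b\,(\xi^0\otimes\xi^-\otimes\xi^+)\qquad\text{for some }b\in\B^\circ .
\]
If $r(x)=\sum x_1\otimes x_2$, then $\Delta(x^+)=\sum x_1^+K_{|x_2|}\otimes x_2^+$ by \cite[3.1.5]{Lu94}. Hence
\begin{align*}
y^\imath&=\sum v^{|b_+|\cdot(\zeta^0+\zeta^-)}\,c^b_{b',b_+}\;\hat b'(\xi^0\otimes\xi^-)\otimes b_+\xi^+,\\
\hat b'(\xi^0\otimes\xi^-)&=\sum v^{|b_-|\cdot\zeta^0}\,c^{b'}_{b_0,b_-}\;\hat b_0\xi^0\otimes b_-\xi^- .
\end{align*}
The second vector is fixed by $\psi_\imath$, and $\psi_\imath\otimes\psi$ acts on it by conjugating the displayed coefficients. Therefore $(\mK\otimes1)(y^\imath)$ is obtained by applying $\sum_{\bnu}v^{\nn(\bnu)}\rho(b)_{\bnu}$ factorwise to $\xi^0\otimes\xi^-\otimes\xi^+$, where
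\[
\nn(\bnu)=\nu^+\cdot(\zeta^0+\zeta^-)-\nu^-\cdot\zeta^0+g(\zeta^0+\nu^0,\zeta^-+\nu^-).
\]
This function is admissible by \eqref{eq:g} and \eqref{eq:g3}. Now apply Theorem~\ref{thm:res}, and then Proposition~\ref{prop:dem} for $I^\sharp$. They show that $(\mK\otimes1)(y^\imath)$ is an $\N[v,v^{-1}]$-combination of canonical vectors for $\Upsilon^\sharp\circ(\psi\otimes\psi\otimes\psi)$.

It remains to identify this operator with $\psi_\imath\otimes\psi^\dagger$. Let $\Theta^\dagger$ be obtained from $\Theta_J$ by substituting $E_{\tau i}$ for $F_i$ in the first factor. The defining property of $\Theta_J$ (\cite[4.1.2]{Lu94}) gives
\[
(1\otimes F_i+E_{\tau i}\otimes K_i^{-1})\,\Theta^\dagger=\Theta^\dagger\,(1\otimes F_i+E_{\tau i}\otimes K_i).
\]
This is the intertwining relation for $B_{(i,+)}$. So the inverse of $\Upsilon\otimes\Theta^\dagger$ satisfies \eqref{eq:rec} at all vertices $(i,0)$ and $(i,+)$ with $i\in J$. It is supported in $\tau$-invariant degrees, and a nonzero such degree has $\nu^0\ne0$ or $\nu^+\ne0$. These equations therefore determine it, by \cite[1.2.15]{Lu94}. Hence $\Upsilon^\sharp=\Upsilon\otimes\Theta^\dagger$.
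\end{proof}

\section{Positivity of $\imath$-canonical bases}

\subsection{}
We return to a quasi-split pair $(\U,\Ui)$ with standard parameters. Thus $\tau$ is defined on all of $I$, and the symmetric Cartan datum is arbitrary. We keep the notation of \S\ref{sub:K}.

\begin{thm}\label{thm:main}
For every $\imath$-canonical basis element $b^\imath$ of $M=M'\otimes L\otimes M''$ we have
\[
(\mK\otimes1)(b^\imath)\in\sum_{b_1^\imath,\,b_2}\N[v,v^{-1}]\;b_1^\imath\otimes b_2,
\]
where $b_1^\imath$ runs over the $\imath$-canonical basis of $M'$ and $b_2$ over the canonical basis of $L^\dagger\otimes M''$.
\end{thm}

\begin{proof}
Write $M=L(\lambda_1)\otimes\cdots\otimes L(\lambda_k)$. We reduce to Proposition~\ref{prop:cartan} for a larger quantum group $\widetilde\U$.

\emph{Step 1: the larger datum.} Let $\widetilde I=I\sqcup\{\infty_0,\infty_1,\dots,\infty_k\}$. For $a\ge1$, join $\infty_a$ to each $i\in I$ by $i\cdot\lambda_a$ edges. Join $\infty_0$ to every other vertex by two edges. The result is connected and of infinite type. Order $\widetilde I$ totally, so that $I$ comes first and the $\tau$-orbits are intervals, and orient all edges upwards.

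Take $J=I$. Let $\Omega_2$ consist of the arrows inside a $\tau$-orbit, all fixed by $\tau$. For $i<\tau i$, give the sign $+1$ to exactly $s_i$ of the arrows $i\to\tau i$. This is possible since $0\le s_i\le-i\cdot\tau i$. Let $\Omega_1$ consist of the other arrows within $I$. Lift $\tau$ to an involution of $\Omega_1$, in such a way that the arrows between two fixed vertices are paired off whenever their number is even. Put $\epsilon_i=2\kappa_i-1$. This is a duality datum with the given parameters.

For $1\le a\le k$, let $\widetilde L_a$ be the simple $\widetilde\U$-module whose highest weight $\Lambda_a$ is the fundamental weight at $\infty_a$. Define the \emph{degree} of a vector of weight $\Lambda_a-\nu$ to be the component of $\nu$ in $\N[\widetilde I\setminus I]$. The part of degree $\infty_a$ is $\U^-F_{\infty_a}\eta$, an integrable highest weight module which we identify with $L(\lambda_a)$. The bar involutions, integral forms and crystal bases correspond, and hence so do the canonical bases. In this way $M$ is a subspace of $\widetilde M=\widetilde L_1\otimes\cdots\otimes\widetilde L_k$.

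\emph{Step 2: the Cartan embedding.} Let $s$ be the leading term of $b^\imath$, and let $y$ be the canonical basis element of $\widetilde M$ with leading term $s$. We claim that $y$ lies in the image of the Cartan embedding.

Apply crystal raising operators to $s$ until a highest weight element $c_1\otimes\cdots\otimes c_k$ is reached. Each $c_a$ has degree $0$ or $\infty_a$. By the tensor product rule (\cite[20.2]{Lu94}), $c_k=\eta$. If $c_{a+1},\dots,c_k$ are all equal to $\eta$, the same rule gives
\[
\varepsilon_j(c_a)\le j\cdot(\Lambda_{a+1}+\dots+\Lambda_k)\qquad(j\in\widetilde I).
\]
The right side vanishes unless $j\in\{\infty_{a+1},\dots,\infty_k\}$. For these $j$ the left side vanishes, because of the degree of $c_a$. So $c_a=\eta$, and the claim follows by descending induction.

Proposition~\ref{prop:cartan} now gives
\begin{equation}\label{eq:big}
(\mK\otimes1)(y^\imath)=\sum_zt_z\,z,\qquad t_z\in\N[v,v^{-1}],
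\end{equation}
a finite sum over distinct hybrid vectors $z$ of $\widetilde M$.

\emph{Step 3: back to $M$.} Say that a tensor whose factors have degrees $d_1,\dots,d_k$ has \emph{type} $(d_1,d_1+d_2,\dots,d_1+\dots+d_k)$. Order the types componentwise. Then $M$ is the part of $\widetilde M$ of one particular type $\mathbf d$.

The quasi-$R$-matrix of $\widetilde\U$ is that of $\U$ plus terms which strictly raise the type. The operators $\Upsilon$, $\Theta_J$ and $G$ preserve the type. Hence $\psi_\imath$, $\mK\otimes1$ and $\psi_\imath\otimes\psi^\dagger$ preserve every $\widetilde M_{\ge\mathbf d'}$, and they induce the operators of the same names on $M=\widetilde M_{\ge\mathbf d}/\widetilde M_{>\mathbf d}$. For $\mK$ this holds up to a power of $v$, coming from the choice of $g$.

By Lemma~\ref{lem:uniq}, an $\imath$-canonical or hybrid vector whose leading term has type $\mathbf d'$ lies in $\widetilde M_{\ge\mathbf d'}$. If $\mathbf d'=\mathbf d$, it projects to the vector of the same kind in $M$ with the same leading term. In particular, the left side of \eqref{eq:big} lies in $\widetilde M_{\ge\mathbf d}$.

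For hybrid vectors with leading terms of type $\mathbf d'$, the components of type $\mathbf d'$ are linearly independent. Looking at the minimal types of the leading terms in \eqref{eq:big}, we see that all these types are $\ge\mathbf d$. Projecting \eqref{eq:big} to $M$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $L=L(0)$. Then $\mK$ is multiplication by a power of $v$, so $t_{b;b_1,b_2}\in\N[v,v^{-1}]$. The vectors $b_1^\imath\otimes b_2$ form a basis of $\Z[v^{-1}]\mathsf S$, and this lattice contains $b^\imath$. Hence $t_{b;b_1,b_2}\in\N[v^{-1}]$.
\end{proof}

\subsection{}
We turn to the modified algebra $\dot\U^\imath$. Its idempotents $1_\zeta$ are indexed by the group $X_\imath=X/\{\lambda+\tau\lambda\mid\lambda\in X\}$, and we write $[\lambda]$ for the class of $\lambda$. In order that $B_i$ be homogeneous, it is understood that the class of the simple root $i$ is zero whenever $\kappa_i\ne0$. We write $\lambda\gg0$ if all $i\cdot\lambda$ are large.

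We use the following facts from \cite[\S7]{BW21}. The basis $\dot\B^\imath$ consists of elements $u_{b,\zeta}\in\dot\U^\imath1_\zeta$, for $b\in\B$ and $\zeta\in X_\imath$. They are bar-invariant, so they commute with $\psi_\imath$ on modules. They are integral, so they preserve the $\Z[v,v^{-1}]$-span of $\mathsf S$. Finally,
\begin{equation}\label{eq:asym}
u_{b,\zeta}\,\eta_\lambda=(b^-\eta_\lambda)^\imath\qquad\text{for }\lambda\gg0\text{ with }[\lambda]=\zeta .
\end{equation}

Let $M$ be a tensor product of integrable highest weight modules, and $B^\imath(M)$ its $\imath$-canonical basis. Each element of $B^\imath(M)$ is fixed by some $1_\zeta$.

\begin{lem}\label{lem:large}
Let $u=u_{b,\zeta}$ and $m=1_\zeta m\in B^\imath(M)$. For $\lambda\gg0$, the vector $u(m\otimes\eta)$ of $M\otimes L(\lambda+\tau\lambda)$ is $\imath$-canonical.
\end{lem}

\begin{proof}
The vector is integral, and it is fixed by $\psi_\imath$ by Lemma~\ref{lem:K}. So it suffices to show that its coordinates are congruent to those of $m\otimes b^-\eta$ modulo $v^{-1}\Q[[v^{-1}]]$.

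The element $u$ is a polynomial in the $B_i$ times $1_\zeta$, so only finitely many degrees matter. In these degrees we identify $L(\Lambda)$ with $\f$ for $\Lambda\gg0$. By \cite[3.1.6]{Lu94},
\[
E_j\,x=\frac{v^{j\cdot(\Lambda-|x|+j)}\,{}_jr(x)-v^{-j\cdot\Lambda}\,r_j(x)}{v-v^{-1}} .
\]
Let $\Lambda$ tend to infinity within the class $\zeta$. Then the action of $B_i$ on $L(\Lambda)$ converges $v^{-1}$-adically to the operator
\[
\mathsf B_i(x)=\theta_ix+\frac{v^{s_i+(\tau i-i)\cdot(\zeta-|x|)+2}}{v-v^{-1}}\;{}_{\tau i}r(x).
\]
Next let $\Lambda=\lambda+\tau\lambda$ tend to infinity, and consider $\Delta(B_i)$ on $M\otimes L(\Lambda)$. The term $B_i\otimes K_i^{-1}$ tends to zero, and $K_{\tau i}K_i^{-1}$ acts on $m$ by $v^{(\tau i-i)\cdot\zeta}$. So $\Delta(B_i)$ converges to an operator which sends $m\otimes x$ to $m\otimes\mathsf B_i(x)$.

It follows that $u(m\otimes\eta)$ converges to $m\otimes x_\infty$, where $x_\infty$ is the limit of $u\eta_\Lambda$ for $[\Lambda]=\zeta$. By \eqref{eq:asym}, $x_\infty\in b+v^{-1}\Z[[v^{-1}]]\B$.
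\end{proof}

\begin{thm}\label{thm:mod}
Let $u\in\dot\B^\imath\cap\dot\U^\imath1_\zeta$. Each of the following is an $\N[v,v^{-1}]$-combination of elements of the indicated basis:
\begin{enumerate}
\item $um$, for $m\in B^\imath(M)$, in the basis $B^\imath(M)$;
\item $uu'$, for $u'\in\dot\B^\imath$, in the basis $\dot\B^\imath$;
\item $\Delta(u)(1_{\zeta'}\otimes1_\mu)$, for $\zeta'\in X_\imath$ and $\mu\in X$ with $\zeta'+[\mu]=\zeta$, in the basis $\dot\B^\imath\otimes\dot\B$;
\item $u1_\mu\in\dot\U$, for $\mu\in X$ with $[\mu]=\zeta$, in the basis $\dot\B$.
\end{enumerate}
\end{thm}

\begin{proof}
We write $\xi\otimes\eta$ for the generator of ${}^\omega L(\lambda')\otimes L(\lambda'')$. By \cite[25.2.1]{Lu94}, the elements of $\dot\B$ which do not kill $\xi\otimes\eta$ are sent bijectively to the canonical basis. A given element of $\dot\B\cap\dot\U1_{\mu}$ is among them if $\lambda''-\lambda'=\mu$ and $\lambda'\gg0$.

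(1) We may assume $m=1_\zeta m$. Let $\delta:{}^\omega L(\tau\lambda)\otimes L(\tau\lambda)\to\Q(v)$ be the $\U$-linear map with $\delta(\xi\otimes\eta)=1$ (\cite[25.1.4]{Lu94}). The trivial module is ${}^\omega L(0)\otimes L(0)$, so $\delta$ takes only the values $0$ and $1$ on the canonical basis. Consider the composite
\[
M\otimes L(\lambda+\tau\lambda)\longrightarrow M\otimes L(\lambda)\otimes L(\tau\lambda)\xrightarrow{\ \mK\otimes1\ }M\otimes{}^\omega L(\tau\lambda)\otimes L(\tau\lambda)\xrightarrow{\ 1\otimes\delta\ }M .
\]
By Theorem~\ref{thm:main}, it sends $\imath$-canonical vectors to $\N[v,v^{-1}]$-combinations of $B^\imath(M)$. By Lemma~\ref{lem:K}, it sends $u(m\otimes\eta)$ to a power of $v$ times $um$. Now apply Lemma~\ref{lem:large}.

(2) Expand $uu'$ in $\dot\B^\imath$, and apply it to $\eta_\lambda$ with $\lambda\gg0$ in the appropriate class. By \eqref{eq:asym}, the finitely many basis elements that occur give distinct elements of $B^\imath(\lambda)$, and $u'\eta_\lambda\in B^\imath(\lambda)$. So (2) follows from (1).

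(3) Choose $\lambda_1,\lambda_2,\lambda_3\gg0$ with $[\lambda_1]=\zeta'$ and $\lambda_3-\tau\lambda_2=\mu$. By \eqref{eq:asym} and the Cartan embedding, $u(\eta\otimes\eta\otimes\eta)$ is $\imath$-canonical in $L(\lambda_1)\otimes L(\lambda_2)\otimes L(\lambda_3)$. Up to a power of $v$, its image under $\mK\otimes1$ is
\[
\Delta(u)\big(\eta\otimes(\xi\otimes\eta)\big)\in L(\lambda_1)\otimes\big({}^\omega L(\tau\lambda_2)\otimes L(\lambda_3)\big).
\]
The finitely many basis elements occurring in $\Delta(u)(1_{\zeta'}\otimes1_\mu)$ give distinct hybrid vectors. So (3) follows from Theorem~\ref{thm:main}.

(4) Repeat the proof of (3) with $\lambda_1=0$.
\end{proof}

\subsection{}
Finally, let $(\U,\Ui)$ be a general pair of symmetric type as in \cite{BW21}, with set of black nodes $I_\bullet$. The subdiagram $I_\bullet$ is $\tau$-stable and of finite type, with longest element $w_\bullet$. The algebra $\Ui$ contains $E_j,F_j,K_j^{\pm1}$ for $j\in I_\bullet$, and
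\[
B_i=F_i+\varsigma_i\,T_{w_\bullet}(E_{\tau i})K_i^{-1}+\kappa_iK_i^{-1}\qquad(i\notin I_\bullet),
\]
where $\varsigma_i\ne0$. The quasi-$K$-matrix commutes with $F_j$ and $K_j$ for $j\in I_\bullet$, and satisfies $B_i\Upsilon=\Upsilon\psi(B_i)$. The $\imath$-canonical basis is defined as in \S\ref{sub:can}.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $i$ be a white node with a black neighbour, and put $I'=I_\bullet\cup\{i,\tau i\}$. Since $B_i\ne\psi(B_i)$, there is a nonzero $\mu\in\N[I']$ with $\Upsilon_\mu\ne0$. Take $\mu$ minimal.

We have $j\cdot\mu=0$ for all $j\in I_\bullet$. As both $i$ and $\tau i$ have black neighbours, $\mu$ is not supported on $\{i,\tau i\}$. So some $j\in I_\bullet$ occurs in $\mu$ with multiplicity $\mu_j>0$. Since $\Upsilon_\mu$ commutes with $F_j$, we have $r_j(\Upsilon_\mu)=0$.

Let $\lambda\gg0$, and suppose that $B^\imath(\lambda)\subset\N[v^{-1}]B(\lambda)$. Let $b\in B(\lambda)$ have weight $\lambda-\mu$. By the minimality of $\mu$ and Lemma~\ref{lem:uniq},
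\[
b^\imath=b+t_b\eta,\qquad\Upsilon_\mu b=(t_b-\overline{t_b})\eta,\qquad t_b\in v^{-1}\N[v^{-1}].
\]
Every monomial $y$ of degree $\mu$ in the $F_a$ is an $\N[v,v^{-1}]$-combination of canonical basis elements (\cite[14.4.13]{Lu94}). Therefore
\begin{equation}\label{eq:sign}
\Upsilon_\mu\,y\eta=\varphi_y(v)\,\eta,\qquad\text{with }\varphi_y(v)\le0\text{ for real }v>1 .
\end{equation}

Now specialize at $v=1$ (\cite[33.1]{Lu94}), where $L(\lambda)$ becomes the simple module $\mathsf L$ of the Kac--Moody algebra. Let $Z\in U(\mathfrak n^+)_\mu$ be the leading coefficient of the expansion of $\Upsilon_\mu$ in powers of $v-1$. Thus $Z\ne0$. By \eqref{eq:sign}, $Zy\eta$ is a non-positive multiple of $\eta$ for every monomial $y$.

Let $\vartheta$ be the character of $U(\mathfrak n^+)$ with $\vartheta(e_a)=1$ for all $a\in I$. The operator $r_j$ becomes the derivation $\partial_j$ with $\partial_je_a=\delta_{aj}$. So $\mu_j\vartheta(Z)=\vartheta(\partial_jZ)=0$.

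For $\nu\le\mu$, the pairing between $U(\mathfrak n^+)_\nu$ and $\mathsf L_{\lambda-\nu}$ is perfect, because $\lambda\gg0$. Define $w_\nu\in\mathsf L_{\lambda-\nu}$ by $xw_\nu=\vartheta(x)\eta$ for all $x\in U(\mathfrak n^+)_\nu$. These are the components of a Whittaker vector: $e_aw_\nu=w_{\nu-a}$, and the root spaces of non-simple positive roots kill $w_\nu$. The Casimir operator (\cite[\S\S2.5--2.6]{Kac}) gives
\[
\Big(\nu\cdot\lambda+\operatorname{ht}\nu-\tfrac12\,\nu\cdot\nu\Big)w_\nu=\sum_af_aw_{\nu-a}.
\]
The scalar on the left is positive for $0<\nu\le\mu$. Hence $w_\mu=\sum_yc_y\,y\eta$, where $y$ runs over all monomials of degree $\mu$ and all $c_y>0$. Since $Zw_\mu=\vartheta(Z)\eta=0$, every $Zy\eta$ vanishes. As the pairing is perfect, $Z=0$, a contradiction.
\end{proof}

The corollary in the introduction follows from Theorems~\ref{thm:A} and~\ref{thm:C}.

\begin{rem}\label{rem:par}
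In this remark the pair is quasi-split, and $[a]$ denotes the quantum integer.

(1) Suppose that all $\kappa_i=0$, and allow $\varsigma_i=\pm v^{s_i}$ with any integers such that $s_i+s_{\tau i}=-i\cdot\tau i$. The vector $B_iB_{\tau i}\eta_\lambda$ is fixed by $\psi_\imath$, which gives
\[
\Upsilon_{i+\tau i}\,F_iF_{\tau i}\eta_\lambda=\mp(v-v^{-1})\,[i\cdot\lambda+s_{\tau i}]\,[\tau i\cdot\lambda]\,\eta_\lambda .
\]
If positivity holds on every $L(\lambda)$, then \eqref{eq:sign} applies with $\mu=i+\tau i$. Large $\lambda$ forces the upper sign. For $\tau i\ne i$, the choice $i\cdot\lambda=0<\tau i\cdot\lambda$ then forces $s_{\tau i}\ge0$. So within this family, Theorem~\ref{thm:A} holds exactly for the standard parameters.

(2) Take type $\mathrm A_3$ with $\tau\neq1$ and $\kappa_2=[2]$. In the second fundamental module, the vectors $m=(B_2-1)\eta=F_2\eta+v^{-2}\eta$ and $m'=B_1B_3m$ are $\imath$-canonical. So is
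\[
(B_2-1)m'-[2]m=F_2F_1F_3F_2\eta+v^{-2}F_1F_3F_2\eta-v^{-1}F_2\eta-v^{-3}\eta .
\]
Thus the condition $\kappa_i\in\{0,1\}$ cannot be omitted. We do not classify the other values of $\kappa_i$ for which positivity holds in particular types.
\end{rem}

\end{document}
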